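\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\N}{\mathbb N}
\newcommand{\kk}{\Bbbk}\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}\newcommand{\ka}{\kappa}
\newcommand{\cD}{\mathcal D}\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}\newcommand{\tY}{\widetilde Y}
\newcommand{\ex}{\mathbf{ex}}\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\gr}{gr}

\begin{document}
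\title[Localization for quantum cluster algebras]{Springer Resolutions and
Derived Localization for Root of Unity Quantum Cluster Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop a Springer theory for the quantum cluster Poisson algebras of Fock
and Goncharov at roots of unity. For every skew-symmetrizable seed with a
reddening sequence, we show that the fibres of the Casimir map have symplectic
singularities and admit a simultaneous crepant partial resolution. Our main
theorem is a derived localization theorem on this resolution. It holds off
finitely many hypersurfaces, which do not depend on the order of the root of
unity. When the general fibre is smooth, the regular central quotients of the
algebra have finite global dimension, and their irreducible representations are
counted by the cohomology of Springer fibres. In the locally acyclic case we
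classify the irreducible representations over all central characters and
compute their dimensions.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Cluster algebras and representations at roots of unity}
Nguyen, Trampel and Yakimov \cite{NTY2} introduced root of unity quantum
cluster algebras and found the classical cluster algebra inside their centers.
They proposed this as a framework for studying all irreducible representations
of quantum algebras at roots of unity. The general results obtained since then
concern representations of maximal dimension. Upper quantum cluster algebras
are maximal orders \cite{HLY}. Under finite generation hypotheses, they are
Azumaya at the smooth points where no frozen variable vanishes \cite{MNTY}.

On a single chart of a cluster Poisson variety, all irreducible representations
have the same dimension \cite{FG}. The algebra of global quantum functions
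behaves differently, since it has smaller representations over singular points.
For Lie algebras in characteristic $p$, such representations are described by
the theorem of Bezrukavnikov, Mirkovi\'c and Rumynin \cite{BMR}, which replaces
them by complexes of twisted sheaves on a Springer fibre. Root of unity analogs
of that theory have been developed for particular families: quantum groups
\cite{BaK,Ta}, double affine Hecke algebras \cite{VV}, and multiplicative
hypertoric varieties \cite{Co,Ga}. Each uses a resolution and a sheaf of
differential operators specific to the family. We construct both the resolution
and the sheaf from a seed, and prove localization in that generality.

\subsection{The Springer map}
Let $U$ be an upper cluster algebra with $N$ variables in each seed, all frozen
variables inverted, and a nondegenerate compatible form $\La$. \emph{We assume
throughout that its exchange matrix has a reddening sequence.} This holds, for
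example, for acyclic seeds and for most moduli spaces of $PGL_n$-local systems
on decorated surfaces \cite{GS}.

A coisotropic lattice $L_0\subset\Z^N$ containing the columns of the exchange
matrix defines a grading of $U$ by $\Gamma=\Z^N/L_0$. Let $A$ be the degree
zero part. The algebra of regular functions on every cluster Poisson variety
with a reddening sequence has this form (Sect.~\ref{ss:X}). The radical $K$ of
$\La$ on $L_0$ is the lattice of Casimir monomials. For a generic and
sufficiently divisible $\chi\in\Gamma$ we obtain maps
\[
\tY:=\Proj\bigoplus_{j\ge0}U^{j\chi}\ \xrightarrow{\ \pi\ }\ Y:=\Spec A
\ \longrightarrow\ H:=\Spec\C[K].
\]
Denote the fibres over $a\in H$ by $\tY_a$ and $Y_a$. They have pure dimension
$2n=\rk L_0-\rk K$.

\medskip\noindent{\bf Theorem A.}
\emph{For all $a\in H$, the schemes $\tY_a$ and $Y_a$ are normal with
symplectic singularities, and $\pi:\tY_a\to Y_a$ is projective, birational and
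crepant. If $Y_a$ is smooth for general $a$, then $\tY_a$ is a symplectic
resolution of $Y_a$ for every $a$.}

\subsection{Derived localization}
Let $\zeta=\ep^{1/2}$ be a primitive $\ell$-th root of unity, where $\ell$ is
\emph{admissible}, that is, coprime to an integer specified in
Sect.~\ref{ss:X}. Let $A_\ep$ be the degree zero part of the root of unity
upper quantum cluster algebra. Its center contains $\C[K]$ and a Frobenius copy
of $A$. For $t\in H$, let $A_{\ep,t}$ be the quotient of $A_\ep$ on which the
Casimirs take the value $t$. It is a finite module over $\cO(Y_a)$, where
$a=t^\ell$. We construct a coherent sheaf of algebras $\cD_t$ on $\tY_a$ with
$\RG(\cD_t)=A_{\ep,t}$. Our main result is the following.

\medskip\noindent{\bf Theorem B.}
\emph{There is a finite set $\Phi\subset(K\times\Z)\setminus\{0\}$, independent
of $\ell$, with the following property. Suppose that $\ell$ is admissible and
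that $t$ is} regular, \emph{meaning that $t(\ka)\ne\zeta^s$ for all
$(\ka,s)\in\Phi$. Then
\begin{equation}\label{eq:main}
\RG:D^b(\operatorname{Coh}(\tY_a,\cD_t))\longrightarrow
D^b(A_{\ep,t}\text{\rm-mod})
\end{equation}
is an equivalence. For every $y\in Y_a$, it identifies the complexes supported
on the Springer fibre $F_y=\pi^{-1}(y)$ with the complexes of modules with
generalized Frobenius character $y$.}

\medskip
No smoothness is assumed here, and $a$ is arbitrary. Among the $\ell^{\rk K}$
points $t$ over a given $a$, the proportion that are not regular is $O(1/\ell)$,
uniformly in $a$. In the smooth case the theorem has precise consequences for
irreducible representations.

\medskip\noindent{\bf Theorem C.}
\emph{Assume that the general fibre of $Y\to H$ is smooth. Let $\ell$ be
admissible and $t\in H$.
\begin{enumerate}
\item $\cD_t$ is an Azumaya algebra of degree $\ell^n$ on $\tY_a$.
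\item The functor \eqref{eq:main} is an equivalence if and only if $A_{\ep,t}$
has finite global dimension. That dimension is then $2n$.
\item If these conditions hold, in particular if $t$ is regular, then the number
of irreducible $A_{\ep,t}$-modules with Frobenius character $y$ equals
\[
\sum_i\dim H^i(F_y,\C).
\]
Moreover, $H^{\rm odd}(F_y,\C)=0$, and the Azumaya locus of $A_{\ep,t}$ is the
smooth locus of $Y_a$.
\end{enumerate}}

\subsection{Locally acyclic cluster algebras}
In the locally acyclic case we can treat all central characters, regular or
not. Let $T=\Hom(\Gamma,\C^*)$. For $y\in Y$, let $z$ be a point of the closed
$T$-orbit in $\Spec U$ over $y$, and let $r$ be the dimension of this orbit.
There is a seed with a set $I$ of pairwise nonadjacent mutable indices such
that $x_i(z)=x_i'(z)=0$ for $i\in I$ and $x_j(z)\neq0$ for $j\notin I$. Let
$w_i$ be the weight of $x_i$ for the stabilizer $T_z$. For a character
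$\lambda$ of $T_z$, set
\[
p(\lambda)=\#\Big\{c\in[0,\ell-1]^I \Bigm| \sum_i c_iw_i=\lambda\Big\}.
\]

\noindent{\bf Theorem D.}
\emph{Assume that $U$ is locally acyclic and that $\ell$ is coprime to a
certain integer depending only on $U$, $\La$ and $L_0$. For each $\lambda$ with
$p(\lambda)>0$ there are $\ell^r$ irreducible $A_\ep$-modules with Frobenius
character $y$ and dimension $p(\lambda)\,\ell^{N/2-|I|-r}$. These modules are
pairwise nonisomorphic and exhaust the irreducible modules over $y$.}

\subsection{Methods}
Theorem B is proved by playing a bound that is uniform in $\ell$ against Morita
equivalences that hold for generic parameters. This strategy is due to Kaledin
\cite{Ka2} in characteristic $p$; see also \cite{BPW,MN,Web}. The tools
normally used for it, such as a contracting $\C^*$-action, a smooth resolution
and microlocal sheaves, are not available here. We replace them by two
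arguments. A toric degeneration, modelled on \cite{GHKK}, gives cohomology
vanishing and the uniform bound. The Morita equivalences at generic $q$ are
deduced from the Frobenius maps at infinitely many roots of unity, and a
theorem of Liardet then determines the shape of the exceptional set.

The last statement of Theorem A parallels a theorem of Namikawa for conical
singularities \cite{Na2}. The local computation behind Theorem D is of
hypertoric type, cf.\ \cite{Co,Ga,MW}.

\medskip\noindent{\bf Remark E.}
We do not determine $\Phi$ explicitly, and for small $\ell$ there may be no
regular $t$. Some regularity condition is necessary (Sect.~\ref{ss:example}).
Outside the locally acyclic case we give no closed formula for the dimensions
of individual irreducible modules.

\subsection{Notation}
We work over $\C$ and set $v=q^{1/2}$ and $\kk=\C[v^{\pm1}]$. The subscripts
$q$ and $\ep$ indicate quantum algebras over $\kk$ and at $v=\zeta$. Classical
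algebras have no subscript. Varieties may be disconnected. For a set of objects
in a triangulated category, $\langle\,\cdot\,\rangle$ denotes the thick
subcategory that they generate.

\section{Preliminaries on quantum cluster algebras}
In this section we fix the setting and state the results on cluster algebras
that we use.

\subsection{Upper quantum cluster algebras}
Let $L=\Z^N$ with basis $e_i$, and let $\ex\subset[1,N]$ be the set of mutable
indices. Let $b^k$, $k\in\ex$, be the columns of the exchange matrix. We fix a
nondegenerate integral skew form with $\La(b^k,e_i)=\delta_{ik}d_k$ and $d_k>0$.
The initial quantum torus has a basis $X^g$, $g\in L$, with
$X^gX^{g'}=v^{\La(g,g')}X^{g+g'}$. The algebra $U_q$ is the intersection of the
quantum tori of all seeds \cite{BZ}. The algebras $U$ and $U_\ep$ are defined in
the same way at $v=1$ and $v=\zeta$ \cite{BFZ,NTY2}. The algebra $U$ has the
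Poisson bracket $\{x^g,x^{g'}\}=\La(g,g')x^{g+g'}$. We write $Z=\Spec U$.

If $\ell$ is odd and coprime to the $d_k$, there is a central embedding
\[
\Fr:U\to U_\ep,\qquad x^g\mapsto X^{\ell g},
\]
given by this formula in every seed \cite[Proposition 4.4]{NTY2}.

\subsection{Cluster Poisson algebras}\label{ss:X}
Let $L_0\subset L$ be a sublattice containing all $b^k$, and let
$K=\{\ka\in L_0\mid\La(\ka,L_0)=0\}$. We assume that
\[
m:=\rk K=N-\rk L_0>0 .
\]
The exchange relations are homogeneous for $\Gamma=L/L_0$, so all our algebras
are $\Gamma$-graded. We denote the graded components by superscripts, and put
$A_q=U_q^0$. The form $\La$ gives a perfect pairing of $K_\Q$ with
$\Gamma_\Q$. For $\ka\in K$, the element $X^\ka$ is a frozen monomial, and
\begin{equation}\label{eq:moment}
X^\ka u=v^{2\La(\ka,\gamma)}uX^\ka\qquad\text{for }u\in U_q^\gamma .
\end{equation}
For $t\in H=\Hom(K,\C^*)$, let $\fm_t\subset\C[K]$ be the ideal generated by the
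elements $X^\ka-t(\ka)$. Thus $A_{\ep,t}=A_\ep/\fm_tA_\ep$.

We call $\ell$ \emph{admissible} if it is coprime to $2$, to the $d_k$, to
$\det\La$, and to the determinant of the form on $L_0/K$. We allow $\ell=1$.

The algebras of \cite{FG} fit in this setting. Consider a lattice $L_0$ with a
skew form $\omega$ and independent mutation vectors $b^k$ such that
$\omega(b^k,L_0)\subset d_k\Z$. Embed $L_0\otimes\Q$ as a coisotropic subspace
of a symplectic space. There the functionals $\omega(b^k,\cdot)/d_k$ are
independent. Choose a full lattice $L\supset L_0$ that they map onto $\Z^\ex$,
and a basis of $L$ in which they are coordinate functions. Rescale $\omega$ and
the $d_k$ to make them integral. The degree zero parts of the resulting cluster
tori are the Fock--Goncharov tori, with their parameter equal to a power of
$q$. So $A_q$ is their algebra of universally Laurent elements. We omit the
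case $m=0$, in which there is no Casimir parameter.

\subsection{Pointed bases}
Let $C=\sum_k\N b^k$. The reddening sequence is used only through the following
result.

\begin{theorem}\label{t:basis}
The algebra $U_q$ has a $\kk$-basis $\{E_g\}_{g\in L}$ that specializes to a
basis of $U$. There is a homogeneous, rational, piecewise linear bijection
$\tau:L\to L$ such that:
\begin{enumerate}
\item All exponents of $E_g$ in the initial seed lie in
$(g+C)\cap(\tau(g)-C)$, and the coefficients of $X^g$ and $X^{\tau(g)}$ are $1$.
\item $X^\ka E_g=v^{\La(\ka,g)}E_{g+\ka}$ for $\ka\in K$.
\end{enumerate}
\end{theorem}

A compatibly pointed basis satisfying (2) is constructed by Fei and Liu
\cite[Theorem 1.1]{FL}. In the skew-symmetric case one can take the quantum
theta basis \cite{DM}. The statements on $\tau$ and on $v=1$ are due to Qin
\cite[Propositions 3.3.11--12 and Theorem 4.3.1]{Q}; see also
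\cite[Lemma 1.2]{FL}. By (2), every $U_q^\gamma$ is a nonzero free
$\kk[K]$-module.

\section{Toric degenerations}
In this section we construct the sheaf $\cD$ and compute its cohomology.

\subsection{A filtration}
Choose a basis $\Theta$ of $L^*_\Q$ consisting of integral functionals that are
positive on all $b^k$, and fix $\theta_0\in\Theta$. For an element $u$ of the
initial torus, let $\deg u$ be the maximum of $|\theta(g)|$ over
$\theta\in\Theta$ and the exponents $g$ of $u$. Then
\[
\rho(g):=\deg E_g=\max_{\theta\in\Theta}\max\{-\theta(g),\ \theta(\tau(g))\}.
\]
For each $\theta$, the extreme terms of distinct $E_g$ are distinct monomials.
Hence
\begin{equation}\label{eq:deg}
\deg\sum_g c_gE_g=\max\{\rho(g)\mid c_g\ne0\},
\end{equation}
and this remains true after specializing $v$. We also have
\begin{equation}\label{eq:lead}
E_gE_{g'}\in v^{\La(g,g')}E_{g+g'}
+\sum_{\theta_0(f)>\theta_0(g+g')}\kk E_f .
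\end{equation}
These two facts show that $\rho$ is subadditive. It is also homogeneous and
piecewise linear. Therefore
\[
\Sigma=\{(g,r)\in L\times\Z\mid\rho(g)\le r\}
\]
is the set of lattice points of a rational polyhedral cone. It has finitely many
points for each $r$.

The Rees algebra of the filtration by $\deg$ has the basis $E_gh^r$,
$(g,r)\in\Sigma$. The functional $\theta_0$ defines a finite filtration in each
$h$-degree. By \eqref{eq:lead}, the associated graded algebra is the twisted
monoid algebra of $\Sigma$. The same holds for $A_q$ and for
$\bigoplus_{j\ge0}U_q^{j\chi}$, with $\Sigma$ replaced by the corresponding
normal affine submonoid. In particular, these algebras are finitely generated
and noetherian on both sides.

At $v=1$ we get a flat degeneration of the Rees algebra of $U$ to a normal toric
algebra. Toric singularities are rational, and rationality persists under
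deformation \cite{El}. Inverting $h$ shows that \emph{$Z$ has rational
singularities}.

\begin{lemma}\label{l:free}
Let $D$ be a commutative $\kk$-algebra that is a domain, and let $M$ be a cyclic
module over $A_q\otimes_\kk D$. Then $M[f^{-1}]$ is free over $D[f^{-1}]$ for
some $f\in D\setminus\{0\}$.
\end{lemma}

\begin{proof}
Write $\gr M$ as the quotient of the Rees algebra of $A_q\otimes D$ by a
homogeneous left ideal $J$. Refine $\theta_0$ to a total group order on $L$. For
$\sigma$ in the monoid of $A_q$, let $J_\sigma\subset D$ be the ideal of lowest
coefficients of the elements of $J$ with lowest term at $\sigma$. By
\eqref{eq:lead}, $J_\sigma\subset J_{\sigma+\sigma'}$. The $\sigma$ with
$J_\sigma\ne0$ form a finitely generated monoid ideal, so one $f\ne0$ lies in
all nonzero $J_\sigma$. The remaining $\sigma$ index a basis of
$(\gr M)[f^{-1}]$, which lifts to a basis of $M[f^{-1}]$.
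\end{proof}

\subsection{Specialization}
From now on $\ell$ is admissible.

\begin{lemma}\label{l:spec}
The specializations of the $E_g$ form a basis of $U_\ep$. Thus
$U_\ep=U_q/(v-\zeta)$.
\end{lemma}

\begin{proof}
They are independent, and they lie in $U_\ep$ because specialization commutes
with mutation \cite[Sect.~5]{NTY2}. Let $0\neq u\in U_\ep$ have lowest exponent
$g$ for the order above. Since $\ell$ is coprime to $\det\La$, each root of
unity torus is Azumaya of degree $e=\ell^{N/2}$ over the Frobenius image of the
classical torus. So the reduced norm of $u$ equals $\Fr(f)$ for some $f\in U$.

The reduced norm multiplies every valuation of the skew field by $e$. Hence $f$
has lowest exponent $(e/\ell)g$ and degree $(e/\ell)\deg u$. Applying
\eqref{eq:deg} to $f$ gives $\rho(g)\le\deg u$. Subtracting a multiple of $E_g$
from $u$ therefore raises the lowest exponent without raising the degree. This
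process terminates.
\end{proof}

\subsection{The sheaves $\cL_j$}
The \emph{orbit cone} of $z\in Z$ is the cone in $\Gamma_\Q$ spanned by the
degrees of the homogeneous functions that do not vanish at $z$. There are
finitely many orbit cones. Fix $\chi\in\Gamma$ of infinite order that lies in no
orbit cone of dimension less than $m$. Put
\[
S_q=\bigoplus_{j\ge0}S_q^j,\qquad S_q^j=U_q^{j\chi}.
\]
Replacing $\chi$ by a multiple, we may assume that the monoid $\Sigma_S$ of
$S_q$ is generated in degrees $j=0,1$. Then $S_q$, $S_\ep$ and $S$ are generated
in degrees $0$ and $1$.

The lowest term of $\Fr(E_g)h^{\ell r}$ is $X^{\ell g}h^{\ell r}$, and
$\Sigma_S$ is finite over $\ell\Sigma_S$. So $S_\ep$ is finite over $\Fr(S)$.

For $j\in\Z$, let $\cL_j$ be the coherent sheaf on $\tY=\Proj S$ associated to
the $\Fr(S)$-module $\bigoplus_iS_\ep^{\ell i+j}$. Put
\[
\cD=\cL_0,\qquad \cD_t=\cD/\fm_t\cD .
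\]
For $f\in S^1$, the sections of $\cL_j$ on $\{f\ne0\}$ form the degree $j\chi$
part of $U_\ep[\Fr(f)^{-1}]$. We have
$\Fr(f)\in S_\ep^1S_\ep^{\ell-1}=S_\ep^{\ell-1}S_\ep^1$. Hence the $\cL_j$ are
invertible $\cD$-bimodules, and
\[
\cL_i\otimes_\cD\cL_j=\cL_{i+j},\qquad \cL_{\ell i}=\cD(i).
\]
Their local sections are direct limits of free $\C[K]$-modules, so they are flat
over $\C[K]$.

\begin{proposition}\label{p:vanish}
We have $\RG(\tY,\cD)=A_\ep$, and $\RG(\tY_a,\cD_t)=A_{\ep,t}$ for all $t$.
\end{proposition}

\begin{proof}
Let $(g_i,r_i)$ be finitely many generators of the degree one part of
$\Sigma_S$ over its degree zero part. The $E_{g_i}$ generate $S^1$ over $S^0$.
For $p\ge1$, the Koszul cochain complex of the central elements
$\Fr(E_{g_i})^p$ has the graded piece
\begin{equation}\label{eq:koszul}
0\to S_\ep^0\to\bigoplus_iS_\ep^{p\ell}\to\bigoplus_{i<i'}S_\ep^{2p\ell}
\to\cdots .
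\end{equation}
We claim that it is exact.

Form the same complex for the Rees algebra and the elements
$\Fr(E_{g_i})^ph^{p\ell r_i}$. It is finite dimensional in each $h$-degree. Its
associated graded complex for $\theta_0$ is the same Koszul complex for the
commutative algebra $\C[\Sigma_S]$, because multiplication by $X^{\ell g}$ is
untwisted. This last complex consists of the global sections of an exact complex
of sums of sheaves $\cO(j)$, $j\ge0$, on the normal toric variety
$\Proj\C[\Sigma_S]$. These sheaves have no higher cohomology
\cite[Theorem 9.2.3]{CLS}. So the toric complex is exact, and hence so is the
Rees complex. Setting $h=1$ proves the claim.

For $p\gg0$, the terms of \eqref{eq:koszul} after the first are the global
sections of an acyclic resolution of $\cD$. Hence $\RG(\cD)=S_\ep^0=A_\ep$. Both
$\cD$ and $A_\ep$ are flat over $\C[K]$, so applying
$\C[K]/\fm_t\otimes^L_{\C[K]}-$ gives the second statement.
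\end{proof}

\section{The Springer map}
In this section we locate the points of $Z$ with infinite stabilizer and prove
Theorem A.

\subsection{Stabilizers}
The ring of functions on the union of the initial torus and the adjacent tori is
$U$ \cite{BFZ}. So the complement of this union in the normal variety $Z$ has
codimension at least two. The tori are symplectic, hence so is the smooth locus
of $Z$.

We use two general results. A variety with rational singularities and symplectic
smooth locus has symplectic singularities \cite[Theorem 6]{Na1}. Such a variety
has a finite stratification by smooth symplectic Poisson subvarieties
\cite[Theorem 2.3]{Ka1}. Both apply to $Z$.

The group $T=\Hom(\Gamma,\C^*)$ acts faithfully on $Z$ and preserves the
bracket. We identify $\operatorname{Lie}T$ with $K\otimes\C$ using $\La$. Then
$\ka\in K$ acts by the Hamiltonian vector field $x^{-\ka}\{x^\ka,\cdot\}$.

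\begin{lemma}\label{l:stab}
There are finitely many pairs $(\ka_i,c_i)\in(K\setminus\{0\})\times\C^*$ such
that all stabilizers are finite over
\[
H^\circ=\{a\in H\mid a(\ka_i)\ne c_i\text{ for all }i\}.
\]
The map $\pi$ is an isomorphism over $H^\circ$, and a power of
$\prod_i(x^{\ka_i}-c_i)$ lies in $U^\chi U^{-\chi}$.
\end{lemma}

\begin{proof}
Only finitely many subgroups of $T$ occur as stabilizers. For each infinite one,
choose a nonzero $\ka\in K$ in its Lie algebra. A point with this stabilizer is
a critical point of $x^\ka$ on its symplectic stratum. A regular function on a
smooth variety has finitely many critical values. This gives the pairs.

Over $H^\circ$ all orbits have the same dimension, so they are closed and their
orbit cones equal $\Gamma_\Q$. Thus $\pi$ is an isomorphism there. Also, at each
point over $H^\circ$ some element of $U^{j\chi}U^{-j\chi}$ with $j>0$ does not
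vanish. Since $U^{j\chi}=U^\chi U^{(j-1)\chi}$, that element lies in the ideal
$U^\chi U^{-\chi}$ of $A$. The Nullstellensatz finishes the proof.
\end{proof}

\subsection{Proof of Theorem A}\label{ss:A}
By the choice of $\chi$, all semistable points have finite stabilizers. So
$\tY=Z^{ss}/T$ is a geometric quotient, and it has rational singularities by
\cite{Bo}.

Given $z\in Z^{ss}$, choose homogeneous functions $f_1,\dots,f_m$ that do not
vanish at $z$ and whose degrees $\gamma_i$ span $\Gamma_\Q$. The vector fields
\[
\xi_i=f_i^{-1}\{f_i,\cdot\}
\]
are $T$-invariant, so they descend to a neighborhood of the image of $z$ in
$\tY$. They satisfy $\xi_i(x^\ka)=\La(\gamma_i,\ka)x^\ka$. Thus they lift a basis
of the invariant vector fields on $H$. Their flows show that \emph{$\tY$ is
analytically isomorphic to $\tY_a\times H$ over $H$, near every point of
$\tY_a$}.

It follows that $\tY_a$ has rational singularities, and that it is smooth
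exactly where $\tY$ is. It also follows that the singular locus of $\tY$ has
open image in $H$. If the general $Y_a$ is smooth, then this image is empty by
Lemma \ref{l:stab}, so every $\tY_a$ is smooth.

A nontrivial element of $T$ acts symplectically, so its fixed locus has
codimension at least two. Only finitely many elements have fixed points on
$Z^{ss}$. Hence, outside codimension two, $\tY$ is a free quotient of a smooth
symplectic variety. On that open set the fibres of $\tY\to H$ are Hamiltonian
reductions, so they are symplectic. The $n$-th power of the Poisson bivector is
a section of the relative anticanonical bundle on the smooth locus of $\tY$. It
has no zeros in codimension one, so it has no zeros. Therefore $\tY_a$ has
symplectic singularities.

The varieties $Y$ and $\tY$ are flat over $H$, so $Y_a$ and $\tY_a$ have pure
dimension $2n$. Proposition \ref{p:vanish} for $\ell=1$ gives
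$R\pi_*\cO_{\tY_a}=\cO_{Y_a}$. Thus $Y_a$ is normal and $\pi$ is birational on
every component. In particular, $\pi$ is an isomorphism outside codimension two
in $Y_a$. The symplectic form therefore descends to the smooth locus of $Y_a$.
Hence $Y_a$ has symplectic singularities and $\pi$ is crepant. \qed

\section{Derived localization}
In this section we prove Theorem B. Consider the left $\cD_t$-modules
\[
P_j=\cL_j/\fm_t\cL_j .
\]
We show that a bounded number of consecutive $P_j$ generate the derived
category, and that for regular $t$ these lie in $\langle P_0\rangle$.

\subsection{A uniform set of generators}
\begin{proposition}\label{p:window}
There is an integer $w$, independent of $\ell$ and $t$, such that
$P_j\in\langle P_{j+1},\dots,P_{j+w}\rangle$ for all $j\in\Z$.
\end{proposition}

\begin{proof}
Let $e=\dim Y+1$. Resolve the right $S_q$-module $S_q/S_q^{>0}$ by finitely
generated graded free modules
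\[
\cdots\to F_2\to F_1\to S_q ,
\]
where the $F_i$ are generated in positive degrees. Let $w$ bound the degrees of
the generators of $F_1,\dots,F_e$. All modules involved are free over $\kk$, so
the resolution stays exact at $v=\zeta$.

The module $S_\ep/S_\ep^{>0}$ sheafifies to zero. We thus obtain an exact
complex of locally projective right $\cD$-modules that ends in $\cD\to0$. It is
locally split. Dualizing and truncating gives a locally split exact sequence of
left $\cD$-modules
\[
0\to\cD\to G_1\to\dots\to G_e\to Q\to0 .
\]
Here each $G_i$ is a sum of copies of $\cL_1,\dots,\cL_w$, and $Q$ is locally
projective.

The class of this sequence lies in
$\Ext^e_\cD(Q,\cD)=H^e(\tY,\mathcal Hom_\cD(Q,\cD))$, which is zero since
$e>\dim\tY$. As in \cite{BV}, we conclude that a shift of $\cD$ is a direct
summand of the complex $G_1\to\dots\to G_e$ in the derived category. Now apply
$\cL_j\otimes_\cD-$ and then $\C[K]/\fm_t\otimes^L_{\C[K]}-$.
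\end{proof}

\subsection{The exceptional parameters}
Let $J=U_q^\chi U_q^{-\chi}$. This is a two-sided ideal of $A_q$.

\begin{proposition}\label{p:res}
There is a finite set $\Phi_0\subset(K\times\Z)\setminus\{0\}$ such that $J$
maps onto $A_{\ep,t}$ whenever $t(\ka)\ne\zeta^s$ for all $(\ka,s)\in\Phi_0$.
\end{proposition}

\begin{proof}
Apply $\Fr$ to the last statement of Lemma \ref{l:stab}. A power of
$\prod_i(X^{\ell\ka_i}-c_i)$ lies in
$U_\ep^{\ell\chi}U_\ep^{-\ell\chi}\subset U_\ep^\chi U_\ep^{-\chi}$. Hence, for
every admissible $\ell$,
\begin{equation}\label{eq:res}
A_{\ep,t}/JA_{\ep,t}\ne0\quad\Longrightarrow\quad
t(\ka_i)^\ell=c_i\ \text{ for some }i .
\end{equation}

The fibres of $A_q/J$ vanish outside the zero set of $J\cap\kk[K]$ in
$\C^*\times H$. Let $W$ be an irreducible component of this zero set, with prime
ideal $\mathfrak p$. It suffices to find $(\ka,s)\ne0$ such that $t(\ka)=v^s$ at
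all points of $W$ where $v$ is a root of unity. If $v$ is constant on $W$, we
take $\ka=0$ and a suitable $s$. So assume that $v$ is not constant on $W$.

The ring $\kk[K]/(J\cap\kk[K])$ embeds in $A_q/J$. After localizing at
$\mathfrak p$, the image of $\mathfrak p$ is nilpotent. So $A_q/J$ has a nonzero
fibre at the generic point of $W$. By Lemma \ref{l:free} with
$D=\kk[K]/\mathfrak p$, its fibres are nonzero on a dense open set $W'\subset W$.

Call an index $i$ \emph{algebraic} if the function $t(\ka_i)$ on $W$ is
algebraic over $\C(v)$. Shrink $W'$ so that the map
$(v,t(\ka_i)):W'\to(\C^*)^2$ is smooth for every other index. For all but
finitely many $\zeta$, the fibre of $W'$ over $v=\zeta$ is nonempty. On such a
fibre, the equations $t(\ka_i)^\ell=c_i$ with $i$ not algebraic define a nowhere
dense set. By \eqref{eq:res}, some point of the fibre satisfies the equation for
an algebraic index.

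Therefore, for one algebraic index $i$, the closure of the image of $W$ under
$(v,t(\ka_i))$ is an irreducible curve that contains points $(\zeta,\eta)$ with
$\eta^\ell=c_i$ for infinitely many $\ell$. These points lie in a subgroup of
$(\C^*)^2$ of finite rank. Liardet's theorem \cite{Li} states that an
irreducible curve with infinitely many points in such a subgroup is a translate
of a subtorus. So
\[
t(\ka_i)^r=cv^s\quad\text{on }W
\]
for some $c\in\C^*$ and integers $r\ne0$ and $s$. Then $c^\ell=c_i^r$ for
infinitely many $\ell$, so $c$ is a root of unity. Raising the equation to the
order of $c$ gives the required pair.
\end{proof}

\subsection{Proof of Theorem B}
Set
\[
\Phi=\{(\ka,\ s+2j\La(\ka,\chi))\mid(\ka,s)\in\Phi_0,\ -w\le j\le-1\}.
\]
By \eqref{eq:moment}, we have $\fm_t\cL_j=\cL_j\fm_{t_j}$, where
$t_j(\ka)=\zeta^{-2j\La(\ka,\chi)}t(\ka)$. If $t$ is regular and
$-w\le j\le-1$, then Proposition \ref{p:res} applies to $t_j$. So there are
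$u_i\in U_\ep^\chi$ and $u_i'\in U_\ep^{-\chi}$ with
\[
\sum_iu_iu_i'\equiv1\pmod{\fm_{t_j}A_\ep}.
\]
Right multiplication by the $u_i$ and the $u_i'$ gives maps
$P_j\to\bigoplus_iP_{j+1}\to P_j$ whose composite is the identity. Thus
$P_{-1},\dots,P_{-w}\in\langle P_0\rangle$. Proposition \ref{p:window} and
downward induction give $P_j\in\langle P_0\rangle$ for all $j\le0$.

Let $M$ be a complex of quasicoherent $\cD_t$-modules with $\RG(M)=0$. Then
\[
\RG(M(i))=R\Hom(P_{-\ell i},M)=0\qquad\text{for all }i\ge0 .
\]
Since $\cO(1)$ is ample, $M=0$. So $P_0=\cD_t$ is a compact generator. By
Proposition \ref{p:vanish} and \cite{Ke1}, $\RG$ is an equivalence of unbounded
derived categories. Its inverse is $\cD_t\otimes^L_{A_{\ep,t}}-$.

The functor $\RG$ preserves bounded coherent complexes because $\pi$ is
projective. For the inverse functor we argue as in \cite{TU}. Let $E$ be a
bounded complex of finitely generated modules, and let $M=\cD_t\otimes^LE$. Then
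$M$ is bounded above and has coherent cohomology. For $i\ll0$, the map
$\RG(\tau_{<i}M)\to\RG(M)=E$ is zero for degree reasons. Hence the map
$\tau_{<i}M\to M$ is zero, and so $\tau_{<i}M=0$. This proves that
\eqref{eq:main} is an equivalence. Both functors are $\cO(Y_a)$-linear, which
gives the statement on supports. \qed

\medskip
Each pair $(\ka,s)\in\Phi$ with $\ka\neq0$ excludes $O(\ell^{m-1})$ of the
$\ell^m$ points over $a$. The pairs with $\ka=0$ exclude finitely many $\ell$.
This gives the estimate stated after Theorem B.

\section{Irreducible representations and Springer fibres}
In this section we prove Theorem C. By Theorem A, its hypothesis implies that
$\tY$ is smooth and that every $\tY_a$ is symplectic.

\subsection{The Azumaya property}
We use the derivations of \cite{DKP,BG} together with the Poisson invariance of
discriminants \cite{NTY1}; compare \cite{MNTY}. Let $f\in U$ be homogeneous. By
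Lemma \ref{l:spec}, $\Fr(f)$ has a homogeneous lift $\tilde f\in U_q$. The
operator $(v-\zeta)^{-1}[\tilde f,\cdot]$ induces a derivation $\partial_f$ of
$U_\ep$. Its restriction to the center does not depend on the lift, so it can be
computed in the initial torus. This gives
\[
\partial_f\Fr(f')=2\ell^2\zeta^{-1}\Fr\{f,f'\}.
\]
Consequently, the Hamiltonian vector fields on $\tY$ and the fields $\xi_i$ of
Sect.~\ref{ss:A} lift locally to derivations of $\cD$. Together they span the
tangent sheaf of $\tY$. So an ideal sheaf preserved by all of them is $0$ or
$\cO_{\tY}$.

The Fitting ideals of $\cD$ are preserved, so $\cD$ is locally free. Derivations
commute with the regular trace, so the discriminant ideal of $\cD$ is preserved
as well. This ideal is nonzero, because the generic fibre of $\cD$ is a division
algebra in characteristic zero. It is therefore the unit ideal. Hence $\cD$ is
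Azumaya over its center, and the center is finite \'etale over $\tY$.

The generic fibre of $\cD$ is the skew field of the quantum torus on $L_0$. As
$\ell$ is admissible, the center of that torus is spanned by the $X^g$ with
$g\in\ell L_0+K$. So the natural map from
$\cO_{\tY}\otimes_{\Fr\C[K]}\C[K]$ to the center of $\cD$ is generically an
isomorphism. Both algebras are finite \'etale over $\tY$, so the map is an
isomorphism. The rank of $\cD$ over its center is $\ell^{\rk L_0-m}=\ell^{2n}$.
Taking the fibre at $t$ proves Theorem C(1).

\subsection{Global dimension}
Suppose that \eqref{eq:main} is an equivalence. Every bounded coherent complex
of $\cD_t$-modules is perfect, so $\cD_t$ classically generates the source of
\eqref{eq:main} and all such complexes are compact. Thus every finitely
generated $A_{\ep,t}$-module has finite projective dimension. The canonical
bundle of $\tY_a$ is trivial, so Serre duality gives
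\[
\Ext^i(E,E')\cong\Ext^{2n-i}(E',E)^*
\]
for irreducible modules $E$ and $E'$. All irreducible modules therefore have
projective dimension $2n$, and this is the global dimension.

Conversely, suppose that the global dimension is finite. Then
$\cD_t\otimes^L-$ is a fully faithful left adjoint of \eqref{eq:main}. We use
the standard Calabi--Yau argument \cite{BMR}. If $\RG(M)=0$, then Grothendieck
duality gives $R\Hom(M,\cD_t)=0$. So the source of \eqref{eq:main} is the
orthogonal direct sum of $\langle\cD_t\rangle$ and the kernel of $\RG$. A simple
skyscraper module is indecomposable and has nonzero sections, so it lies in
$\langle\cD_t\rangle$. An object of the kernel is then orthogonal to all simple
skyscraper modules, hence is zero. This proves Theorem C(2).

\subsection{The number of irreducible modules}
Let $R$ be the Koszul dg algebra over $\cO(Y_a)$ on a set of generators of the
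maximal ideal of $y$. Then $\cD_t\otimes R$ is a compact generator of its own
derived category of modules. Its dg algebra of global sections is
$A_{\ep,t}\otimes R$. The two perfect categories are therefore equivalent, and
they have the same periodic cyclic homology $HP_*$. We compute this in two ways.

By Goodwillie's theorems \cite{Go}, $HP_*$ of a connective dg algebra is
unchanged on passing to $H_0$ and to a quotient by a nilpotent ideal. So
$HP_1(A_{\ep,t}\otimes R)=0$, and $\dim HP_0(A_{\ep,t}\otimes R)$ is the number
of irreducible modules over $y$.

On the other side, $HP_*$ satisfies Zariski descent \cite{Ke2}, so we can work
on a finite affine cover. Goodwillie's theorem replaces $\cD_t\otimes R$ by the
Azumaya algebra $\cD_t|_{F_y}$. In characteristic zero, the inclusion of the
center in an Azumaya algebra induces an isomorphism on $HP_*$ \cite{TV}.
Finally,
\[
HP_i(F_y)=\bigoplus_jH^{i+2j}(F_y,\C)
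\]
by \cite{We}. Comparing the two computations gives the count and the vanishing
of odd cohomology.

If $y$ is smooth, then the crepant map $\pi$ is an isomorphism near $y$, so
$A_{\ep,t}$ is Azumaya there. If $y$ is singular, then $F_y$ is projective of
positive dimension, so $H^0(F_y)$ and $H^2(F_y)$ are nonzero. There are then at
least two irreducible modules over the point $y$ of the center $\cO(Y_a)$, so
$y$ is not an Azumaya point. This proves Theorem C(3). \qed

\section{Locally acyclic cluster algebras}
In this section we prove Theorem D and compare it with Theorem C in an example.

\subsection{Proof of Theorem D}
By \cite{Mu}, $Z$ is covered by finitely many cluster localizations whose
mutable indices are pairwise nonadjacent. Choose one that contains $z$. If $x_i$
or $x_i'$ is nonzero at $z$, mutate if necessary and freeze $i$. This gives a
seed and a set $I$ as in the introduction, with finitely many possibilities in
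all. We work in this seed. Let $L'=\bigoplus_{j\notin I}\Z e_j$, and let $\cT'$
be its quantum torus at $v=\zeta$.

\emph{The irreducible $U_\ep$-module over $z$.}
For $i\in I$, the element $y_i=X^{b^i}$ is central in $\cT'$. Up to units of
$\cT'$ in the first two relations, we have
\[
X_iX_i'=1+\zeta^{-d_i}y_i,\qquad X_i'X_i=1+\zeta^{d_i}y_i,\qquad
y_iX_i=\zeta^{2d_i}X_iy_i .
\]

The localization of $U_\ep$ at the $X_j$, $j\notin I$, is generated by $\cT'$
and the $X_i,X_i'$ with $i\in I$. Indeed, consider a $\Z^I$-homogeneous element
of multidegree $c$ that is Laurent in the adjacent seeds. For each $i$ with
$c_i<0$, its coefficient in $\cT'$ is divisible by the product of binomials in
$y_i$ that occurs in $(X_i')^{-c_i}$. The $y_i$ are independent central
monomials, so the coefficient is divisible by the product over all such $i$.

The form $\La$ is nondegenerate modulo $\ell$, so the center of $\cT'$ is
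generated by $\Fr\C[L']$ and the $y_i$. There is therefore a unique irreducible
$\cT'$-module $V_0$ over $z$ with $y_i=-\zeta^{d_i}$ for all $i\in I$. Its
dimension is $\ell^{N/2-|I|}$.

On an irreducible $U_\ep$-module $V$ over $z$, we have
$X_i^\ell=(X_i')^\ell=0$. The $X_i'$ commute up to scalars, so their joint
kernel is nonzero. By the first relation, this kernel contains $V_0$. The other
two relations show that
\[
V=\bigoplus_{c\in[0,\ell-1]^I}X^cV_0 ,
\]
with each summand of dimension $\dim V_0$. So $V$ is unique. It is generated by
$V_0$ subject to the relations $X_i'V_0=X_i^\ell V_0=0$.

\emph{Restriction to $A_\ep$.}
The algebra $U_\ep$ is Cayley--Hamilton for the reduced trace \cite{HLY}. An
element $u\in A_\ep$ that kills $V$ is nilpotent in the fibre of $U_\ep$ at $z$.
So the coefficients of its characteristic polynomial vanish at $z$ \cite{Pr}.
These coefficients lie in $\Fr(A)$, so $u$ is nilpotent in the fibre of $A_\ep$
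at $y$. Hence the irreducible $A_\ep$-modules over $y$ are those of the image of
$A_\ep$ in $\End V$.

Let $\Gamma_z$ be the image of $L'$ in $\Gamma$. It has rank $r$, and
$\Gamma/\Gamma_z$ is the character group of $T_z$. The fibre of $U_\ep$ at $z$
is graded by $\overline\Gamma=\Gamma/\ell\Gamma_z$. Since the orbit of $z$ is
closed, each element of $\Gamma_z$ is the degree of a function that does not
vanish at $z$. Multiplying by the Frobenius images of these functions shows that
the degree zero part of the fibre is the image of $A_\ep$.

For $\ell$ coprime to a fixed integer, the group $\Gamma_z/\ell\Gamma_z$ has
order $\ell^r$, and $\La$ embeds it in $\Hom(K,\Z/\ell)$. By \eqref{eq:moment},
the eigenspaces of the Casimirs in $V_0$ then define a grading by
$\Gamma_z/\ell\Gamma_z$ with components of equal dimension. The relations
defining $V$ are homogeneous, so $V$ is $\overline\Gamma$-graded. The image of
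$A_\ep$ is thus
\[
(\End V)^0=\prod_{\delta\in\overline\Gamma}\End V^\delta .
\]
Its irreducible modules are the nonzero $V^\delta$. There are $\ell^r$ elements
$\delta$ over each $\lambda\in\Gamma/\Gamma_z$, and for each of them
$\dim V^\delta=p(\lambda)\ell^{-r}\dim V_0$. \qed

\subsection{An example: the $A_1$ singularity}\label{ss:example}
Let $N=4$, $\ex=\{1,2\}$, $b^1=e_3$ and $b^2=e_4$. Let
$\La(e_3,e_1)=\La(e_4,e_2)=1$ be the only nonzero pairings, up to skew symmetry.
Take $L_0$ to be spanned by $e_1+e_2$, $e_3$ and $e_4$. Then $K=\Z(e_3-e_4)$, and
$Y_a$ is the surface
\[
uu'=(1+ax_4)(1+x_4),\qquad x_4\neq0 .
\]
It is smooth for $a\ne1$. For $a=1$ it has one singular point $y$, with
$F_y=\mathbb P^1$.

At this point $I=\{1,2\}$, $r=0$ and $(w_1,w_2)=(1,-1)$. Theorem D gives
irreducible modules of dimension $\ell-|\lambda|$ for $|\lambda|<\ell$, and
their Casimir characters correspond to the residues of $\lambda$ modulo $\ell$.
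For each nonzero residue there are two modules, in agreement with Theorem C. For
the zero residue there is only one, so \eqref{eq:main} is not an equivalence for
that value of $t$. Thus the regularity condition in Theorem B cannot be omitted.

\end{document}
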